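\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Ballisticity at the critical force]{Ballisticity at the critical force for quenched\\ random walks in random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K37, 82B44, 82D60.}
\keywords{Random walk in random potential, stretched polymer, critical drift, corrector, tilted free energy.}

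\begin{abstract}
A random walk on $\Z^d$ is pulled by a constant force $\theta$, killed by a bounded i.i.d.\ potential, and conditioned to survive $n$ steps in a fixed environment. Its free energy vanishes on a convex body $\K$ of forces. The walk is known to be sub-ballistic in the interior of $\K$ and ballistic outside $\K$. We prove that it is ballistic on the boundary of $\K$, in every dimension and at every strength of the disorder. In fact, it moves at a speed bounded away from zero over every time interval longer than a power of $\log n$. In one dimension we obtain a law of large numbers with an explicit velocity.

On the boundary of $\K$, resting and travelling have the same exponential cost, so large deviation theory cannot choose between them. We compare them with finite-volume correctors, which continue to exist slightly beyond the edge of the flat piece of the free energy. If the potential has an atom at its minimum, the same estimates show that the critical window has width of order $(\log n)^{-2/d}$, and that a slowdown at the critical force has a cost of order $n(\log n)^{-2/d}$.
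\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random walks in random potential under a constant force}

Let $d\ge1$, and let $(V(x))_{x\in\Z^d}$ be i.i.d.\ nonnegative random variables on a probability space $(\Omega,\mathcal F,\PP)$. We call $V$ the potential. Write $P_x$ and $E_x$ for the law and expectation of a simple symmetric random walk $(X_i)_{i\ge0}$ started at $x$. For $n\ge0$ and $\theta\in\R^d$, set
\[
Z_n(x,y)=E_x\Big[e^{-\sum_{i=0}^{n-1}V(X_i)}\one_{\{X_n=y\}}\Big],\qquad
Z_n^\theta(x)=\sum_yZ_n(x,y)e^{\theta\cdot(y-x)},
\]
and $Z_n^\theta=Z_n^\theta(0)$. The quenched path measure with force $\theta$ is
\begin{equation}\label{Q}
Q_n^\theta(\,\cdot\,)=\frac1{Z_n^\theta}E_0\Big[e^{-\sum_{i=0}^{n-1}V(X_i)+\theta\cdot X_n}\,;\,\cdot\,\Big].
\end{equation}
It is the law of a biased walk that is killed by $V$ and conditioned to survive $n$ steps. It is also known as the stretched polymer measure.

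Throughout, $|\cdot|$ is the maximum norm, $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$ and $B_r=B_r(0)$. Positive constants $c$ and $C$ depend only on $d$ and the law of $V(0)$, and may change from line to line. In a statement about the environment, \emph{for large $n$} means for $\PP$-a.e.\ $\omega$ and all $n\ge n_0(\omega)$, where $n_0$ does not depend on $\theta$ or on any other parameter in the statement.

\subsection{Overview of the results}

The tilted free energy
\begin{equation}\label{Lambda}
\Lambda(\theta)=\lim_{n\to\infty}\frac1n\log Z_n^\theta
\end{equation}
has a flat piece $\K=\{\Lambda=0\}$. Forces in the interior of $\K$ do not give the walk a positive speed, and forces outside $\K$ do (see Section \ref{known}). This leaves the critical forces $\theta\in\partial\K$. For the annealed model in $d\ge2$, they were treated by Ioffe and Velenik \cite{IVcrit}. To our knowledge, the quenched case has been open since Sznitman \cite{Szn94} found the transition. We show that critical forces are ballistic.

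The flat piece and its edge are also studied in the work of Yilmaz and Zeitouni \cite{YZ} on controlled walks in one dimension. They identify the free energy by playing two constructions against each other. On the flat piece, the walk goes to a long favorable interval and stays there. Off the flat piece, a generating function of hitting times provides a corrector, and iterating the corrector equation bounds the partition function. We work with the Green function of a box of side of order $n$ in $\Z^d$, which can be viewed as a finite-volume corrector. Favorable regions in such a box have limited size. Consequently this corrector exists slightly \emph{inside} the flat piece, and this margin is enough to decide the critical case.

\subsection{Assumptions on the potential}

We assume that, for some $b<\infty$,
\begin{equation}\label{ass}
0\le V(0)\le b,\qquad \operatorname{ess\,inf}V(0)=0,\qquad \PP(V(0)>0)>0.
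\end{equation}
Adding a constant to $V$ does not change \eqref{Q}, so this covers every bounded nonconstant i.i.d.\ potential.

\begin{definition}
A cube on which $V\le\delta$ is called a $\delta$-clearing.
\end{definition}

Clearings are the hills of \cite{YZ}, where the potential has the opposite sign.

\begin{example}
The Bernoulli potential with $\PP(V(0)=0)=p$ and $\PP(V(0)=b)=1-p$ satisfies \eqref{ass} for all $p\in(0,1)$ and $b>0$. The zeros of $V$ are allowed to percolate.
\end{example}

We record three elementary bounds. Let $\kappa=-\log\EE[e^{-V(0)}]>0$, and let $R_k$ be the number of distinct sites among $X_0,\dots,X_{k-1}$. For every fixed path,
\begin{equation}\label{annealed}
\EE\Big[e^{-\sum_{i=0}^{k-1}V(X_i)}\Big]\le e^{-\kappa R_k}.
\end{equation}
If $R_k\le k^{1/3}$, the walk stays in $B_{k^{1/3}}$ up to time $k-1$, which has probability at most $Ce^{-ck^{1/3}}$. Hence
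\begin{equation}\label{range}
E_0\big[e^{-\kappa R_k/2}\big]\le Ce^{-ck^{1/3}}.
\end{equation}
Finally, the principal Dirichlet eigenfunction of $B_r$ is largest at the origin, so for integers $r\ge1$,
\begin{equation}\label{stay}
P_0(X_i\in B_r\text{ for all }i\le k)\ge\cos^k\big(\pi/(2r+2)\big).
\end{equation}

\subsection{Known cases: Noncritical forces}\label{known}

\begin{theorem}[Zerner \cite{Zer}, Flury \cite{Flu}]\label{old}
Assume \eqref{ass}. For every $\theta$, the limit \eqref{Lambda} exists $\PP$-a.s.\ and is deterministic. Moreover, $\PP$-a.s.:
\begin{itemize}
\item[(a)] if $\theta$ is in the interior of $\K$, then $Q_n^\theta(|X_n|\ge\delta n)\to0$ for every $\delta>0$;
\item[(b)] if $\theta\notin\K$, then $Q_n^\theta(|X_n|\le\delta n)\to0$ for some $\delta>0$.
\end{itemize}
\end{theorem}

We use only the existence of the limit, for which \cite[Appendix A]{YZ} gives a short proof.

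The function $\Lambda$ is convex and even. Sending the walk to a $\delta$-clearing of radius $r$ and using \eqref{stay} gives $\Lambda\ge-\delta+\log\cos(\pi/(2r+2))$ for all $\delta>0$ and $r\ge1$. Thus $\Lambda\ge0$. Since $|X_n|_1\le R_n$, \eqref{annealed} gives $\EE[Z_n^\theta]\le1$ when $|\theta|\le\kappa$. Restricting to a straight path gives
\begin{equation}\label{straight}
Z_n^\theta(x)\ge e^{n(|\theta|-b-\log2d)}.
\end{equation}
Therefore $\K$ is a compact convex set with
\begin{equation}\label{Kbounds}
\{|\theta|\le\kappa\}\subset\K\subset\{|\theta|\le b+\log2d\}.
\end{equation}
Its gauge and its support function are
\[
\rho(\theta)=\inf\{a>0:\theta\in a\K\},\qquad \alpha(y)=\max_{\theta\in\K}\theta\cdot y.
\]
The critical forces are those with $\rho(\theta)=1$, and $\alpha$ is the Lyapunov norm of \cite{Zer}. We will use that $\alpha(y)\ge\kappa|y|$ and $\theta\cdot y\le\rho(\theta)\alpha(y)$.

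\section{Results}

\subsection{Ballisticity at critical forces}

\begin{theorem}[Ballisticity]\label{main}
Assume \eqref{ass}. There are constants $v,c_1>0$ such that the following holds for large $n$. If
\[
\rho(\theta)\ge1-c_1(\log n)^{-2/d},
\]
then for all integers $j\ge0$ and $t\ge(\log n)^{14}$ with $j+t\le n$,
\begin{equation}\label{mainbound}
Q_n^\theta\big(|X_{j+t}-X_j|\le vt\big)\le\exp\big(-c_1t(\log n)^{-2/d}\big).
\end{equation}
In particular, $\PP$-a.s., $Q_n^\theta(|X_n|\le vn)\to0$ for every $\theta\in\partial\K$.
\end{theorem}

Together with Theorem \ref{old}(a), this completes the phase diagram: the walk is ballistic if and only if $\theta$ is not in the interior of $\K$. The right-hand side of \eqref{mainbound} can be summed over $j$ and $t$. Hence, with $Q_n^\theta$-probability tending to one, the walk has speed at least $v$ over \emph{all} time intervals of length at least $(\log n)^{14}$. We have not optimized the exponent $14$.

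\subsection{The free energy and the endpoint}

Let
\[
\chi=\frac2d+\frac12,\qquad \sigma_n=n^{1/2}(\log n)^\chi.
\]

\begin{theorem}[Free energy near the edge]\label{free}
Assume \eqref{ass}. For large $n$ and every $\theta\in\K$, with $s=1-\rho(\theta)$,
\begin{equation}\label{freebound}
-Csn-C\sigma_n\le\log Z_n^\theta\le-cn\min\{s,(\log n)^{-2/d}\}+C\sigma_n.
\end{equation}
If $\theta\in\partial\K$, then also
\begin{equation}\label{cone}
Q_n^\theta(X_n=y)\le e^{\theta\cdot y-\alpha(y)+C\sigma_n}\quad\text{for every }y\in\Z^d.
\end{equation}
\end{theorem}

Thus the convergence in \eqref{Lambda} is at best logarithmic inside the flat piece, but has rate $n^{-1/2+o(1)}$ on its boundary. The set $\{y:\alpha(y)=\theta\cdot y\}$ is the outer normal cone of $\K$ at $\theta$. So at a critical force, $X_n/n$ concentrates on the part of this cone where $|y|\ge v$.

\begin{corollary}\label{corner}
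Assume \eqref{ass}. If $\theta\in\partial\K$ and $s\ge0$, then $\Lambda((1+s)\theta)\ge\kappa vs$. In particular, $\Lambda$ is not differentiable at any point of $\partial\K$.
\end{corollary}

\subsection{Slowdown and the critical window}

The power $2/d$ appears twice in Theorem \ref{main}. Neither occurrence can be improved in general.

\begin{theorem}[Sharpness]\label{sharp}
Assume \eqref{ass} and $\PP(V(0)=0)>0$. For large $n$ and every $\theta\in\K$:
\begin{itemize}
\item[(a)] $Q_n^\theta(|X_n|\le\sqrt n)\ge\exp\big(-Cn(\log n)^{-2/d}\big)$;
\item[(b)] if $s=1-\rho(\theta)>0$, then
\[
Q_n^\theta\Big(|X_n|\ge\frac{Cn}{s(\log n)^{2/d}}\Big)\le\exp\big(-n(\log n)^{-2/d}\big).
\]
\end{itemize}
\end{theorem}

For forces $\theta_n$ that depend on $n$, the walk is therefore ballistic if $(1-\rho(\theta_n))(\log n)^{2/d}$ stays below $c_1$, and sub-ballistic if this quantity tends to infinity.

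\subsection{The critical velocity in one dimension}

When $d=1$, we have $\K=[-\theta_c,\theta_c]$ for some $\theta_c>0$. Define
\begin{gather*}
m_k(x)=E_x\Big[e^{-\sum_{i=0}^{k-1}V(X_i)};\ X_k=x,\ \min_{i\le k}X_i\ge x\Big],\\
T(x)=1+\frac{\sum_{k\ge0}km_k(x)}{\sum_{k\ge0}m_k(x)}.
\end{gather*}
Since $m_0=1$, the bounds \eqref{annealed} and \eqref{range} give $\EE[T(0)]<\infty$.

\begin{theorem}[Law of large numbers]\label{lln}
Assume \eqref{ass} and $d=1$, and let $v_c=1/\EE[T(0)]$. Then $\PP$-a.s., for every $\delta>0$,
\[
Q_n^{\pm\theta_c}\big(|X_n\mp v_cn|\ge\delta n\big)\to0.
\]
\end{theorem}

\begin{remark}
For $d\ge2$ we do not prove that $X_n/n$ converges. As far as we know, this is open for general disorder even when $\theta\notin\K$, where it would follow from differentiability of $\Lambda$. We also do not treat unbounded potentials or hard traps.
\end{remark}

\subsection{Some previous results on the ballistic transition}

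The transition was found by Sznitman for Brownian motion in a Poissonian potential \cite{Szn94,SznBook}. Its lattice version rests on the shape theorem and large deviation principle of Zerner \cite{Zer}, and is due to Flury \cite{Flu}. See \cite{IVsurvey} for a survey. In \cite{Szn95}, Sznitman used lattice animals to prove that the time needed to cross to a distant point has linearly growing mean, and he obtained exponential estimates for that time. Linear crossing times produce a corner in the free energy, so Corollary \ref{corner} is a lattice version of a known phenomenon. For $d=1$ it is proved in \cite[Appendix D]{YZ}. A corner does not determine the critical behavior, however. It means that the rate function of $X_n/n$ vanishes on a whole segment issuing from the origin.

More is known for the annealed model. Kosygina and Mountford \cite{KM} proved positivity of crossing velocities. Ioffe and Velenik \cite{IVcrit} proved ballisticity, a law of large numbers and a central limit theorem at critical forces for $d\ge2$. Ding, Fukushima, Sun and Xu \cite{DFSX} described the subcritical phase for Bernoulli obstacles. These arguments use the translation invariance of the annealed path weights, which is absent in a fixed environment. Theorem \ref{main} is the quenched counterpart of the ballisticity statement in \cite{IVcrit}.

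Several of our tools come from elsewhere. Proposition \ref{beyond} is an estimate of the type in \cite{Szn95}, made uniform in both endpoints. We prove it using loop erasure \cite{LL} and a greedy path bound in the spirit of \cite{CGGK}. Concentration of crossing costs goes back to \cite{Szn96}, and Talagrand's inequality was applied to them in \cite{IVsurvey,Sod}. The passage from concentration to a bound on the mean by doubling the scale is an idea from first-passage percolation \cite{Ale}, used for viscous Hamilton--Jacobi equations in \cite{AC}. What we add is a lower bound on the \emph{fixed-time} partition function at the critical force, uniform in the starting point, and a path surgery that turns it into Theorem \ref{main}.

\section{Summary of the proofs}

\subsection{Beyond the edge}

Give each step of the walk a reward $\lambda$. In infinite volume, the resulting Green function diverges for every $\lambda>0$, because there are arbitrarily large clearings. In $B_N$, it is finite up to $\lambda=\ep_N$, where $\ep_N$ has order $(\log N)^{-2/d}$. We show that the reward changes the logarithm of the Green function between $x$ and $y$ by at most $C\lambda|x-y|$, plus a small error. It follows that paths which spend a time $t$ covering a distance less than $vt$ carry a fraction at most $e^{-\ep_Nt/4}$ of the weight of all paths with the same endpoints.

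\subsection{At the edge}

The logarithm of the Green function of a box of radius $r$ fluctuates by at most $r^{1/2}$, up to logarithms. If $\theta\in\K$, the tilted Green function cannot be larger than these fluctuations allow, since otherwise concatenation would give $\Lambda(\theta)>0$. If $\theta\in\partial\K$, it cannot be much smaller on the entire boundary of the box, since otherwise it would decay exponentially and $\theta$ would be an interior point. Splitting paths at time $u$ then shows that $u$ steps cost at most $u^{1/2}$, up to logarithms, from any starting point in $B_n$.

\subsection{Ballisticity}

Suppose that a path has a slow piece of duration $t$. Replace that piece by a faster one with the same endpoints, and use the time saved to extend the path at its free end. The first operation gains a factor $e^{\ep_Nt/4}$. The second loses a factor whose logarithm is $t^{1/2}$, up to powers of $\log n$. The gain wins as soon as $t$ exceeds a power of $\log n$.

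\section{Finite-volume correctors}

\subsection{Path weights and the corrector equation}

A nearest-neighbor path $\pi=(x_0,\dots,x_k)$ has length $|\pi|=k$ and weight
\[
w(\pi)=(2d)^{-k}e^{-\sum_{i=0}^{k-1}V(x_i)}.
\]
Weights multiply under concatenation. For a finite set $A$, let $Z_{k,A}(x,y)$ be the total weight of the paths of length $k$ from $x$ to $y$ that stay in $A$. For $\lambda\in\R$, put
\[
G_A^\lambda(x,y)=\sum_{k\ge0}e^{\lambda k}Z_{k,A}(x,y),\qquad G_A=G_A^0.
\]
When it is finite, $f=G_A^\lambda(\cdot,y)$, extended by zero, satisfies
\[
e^{-\lambda}f(x)=\frac1{2d}\sum_{|e|_1=1}e^{-V(x)}f(x+e),\qquad x\in A\setminus\{y\}.
\]
In other words, the increments of $\log f(x)-\theta\cdot x$ solve the corrector equation of \cite[Section 4]{YZ} at the level $-\lambda$. The correctors of \cite{YZ} correspond to $\lambda<0$. We will mostly take $\lambda>0$.

If $A$ is a cube of radius $r\ge1$ and $x,y\in A$, then
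\begin{equation}\label{crude}
e^{-C|x-y|}\le G_A(x,y)\le Cr^2.
\end{equation}
The lower bound comes from a shortest path, and the upper bound from the mean exit time of the free walk. Define
\[
\mu_r(y)=\EE\big[\log G_{B_r}(0,y)\big],\qquad y\in B_r.
\]

\subsection{Good environments}

\begin{proposition}\label{good}
There are constants $c_0,C_0>0$ such that, with $\ep_N=c_0(\log N)^{-2/d}$ and $N$ sufficiently large, the following hold on an event $\Omega_N$ of probability at least $1-N^{-2}$.
\begin{itemize}
\item[(G1)] For $A\subset B_N$, $x,y\in A$ and $k\ge0$,
\[
Z_{k,A}(x,y)\le e^{(V(y)-V(x))/2}e^{-2\ep_Nk}.
\]
\item[(G2)] Let $Y(x)=\sum_{k\ge1}ke^{\ep_Nk}Z_{k,B_N}(x,x)$. Every self-avoiding path $\gamma$ in $B_N$ satisfies
\[
\sum_{x\in\gamma}Y(x)\le C_0\big(|\gamma|+(\log N)^{13}\big).
\]
\item[(G3)] For $x\in B_N$,
\[
\sum_{k\ge0}E_x\Big[e^{-\sum_{i=0}^{k-1}V(X_i)+\kappa R_k/2}\Big]\le N^{C_0}.
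\]
\item[(G4)] For $x\in B_N$, integers $r\in[\log N,N]$ and $y\in B_r$,
\[
\big|\log G_{B_r(x)}(x,x+y)-\mu_r(y)\big|\le C_0r^{1/2}(\log N)^\chi.
\]
\end{itemize}
\end{proposition}

\begin{proof}
The sum in (G3) has finite expectation by \eqref{annealed} and \eqref{range}. By Markov's inequality and a union bound, (G3) fails with probability at most $CN^{-3}$ if $C_0\ge d+3$. Appendices \ref{appgap}, \ref{appgreedy} and \ref{appconc} give the same bound for (G1), (G2) and (G4), respectively.
\end{proof}

By the Borel--Cantelli lemma, $\Omega_{4n}$ occurs for large $n$. Whenever a time horizon $n$ is present, we take $N=4n$ and work on $\Omega_N$.

\subsection{The corrector beyond the edge}

\begin{proposition}\label{beyond}
There is a constant $C_1$ such that, for $N$ sufficiently large, on $\Omega_N$,
\[
G_{B_N}^\lambda(x,y)\le G_{B_N}(x,y)\exp\Big(C_1\lambda\big(|x-y|+(\log N)^{13}\big)\Big)
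\]
for all $x,y\in B_N$ and $0\le\lambda\le\ep_N$.
\end{proposition}

\begin{proof}
Let $\gamma=(\gamma_0,\dots,\gamma_m)$ be a self-avoiding path from $x$ to $y$ in $B_N$, and put $A_i=B_N\setminus\{\gamma_0,\dots,\gamma_{i-1}\}$. A path in $B_N$ whose chronological loop erasure is $\gamma$ is obtained, in exactly one way, by inserting at each $\gamma_i$ a loop in $A_i$, possibly of length zero (see \cite[Section 9.5]{LL}). Therefore
\begin{equation}\label{loops}
G^\lambda_{B_N}(x,y)=\sum_\gamma W^\lambda(\gamma),\qquad
W^\lambda(\gamma)=e^{\lambda m}w(\gamma)\prod_{i=0}^mG_{A_i}^\lambda(\gamma_i,\gamma_i).
\end{equation}
For $z\in A\subset B_N$ we have $G_A(z,z)\ge1$, and hence
\[
\log\frac{G_A^\lambda(z,z)}{G_A(z,z)}\le G_A^\lambda(z,z)-G_A(z,z)
=\sum_{k\ge1}(e^{\lambda k}-1)Z_{k,A}(z,z)\le\lambda Y(z).
\]
By (G2),
\[
W^\lambda(\gamma)\le W^0(\gamma)\exp\big((C_0+1)\lambda|\gamma|+C_0\lambda(\log N)^{13}\big).
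\]
The loop erasure of $(X_0,\dots,X_k)$ has at most $R_k$ steps. So (G3) gives $\sum_\gamma W^0(\gamma)e^{\kappa|\gamma|/2}\le N^{C_0}$. Let $a=2(C_0+1)\lambda/\kappa$, which is less than $1$ when $N$ is large. By H\"older's inequality,
\[
\sum_\gamma W^0(\gamma)e^{(C_0+1)\lambda|\gamma|}\le G_{B_N}(x,y)^{1-a}N^{C_0a}.
\]
Finally, $G_{B_N}(x,y)^{-a}\le e^{Ca|x-y|}$ by \eqref{crude}. The last three bounds give the claim.
\end{proof}

From now on, $v=1/(8C_1)$.

\begin{lemma}\label{slow}
For large $n$, if $t\ge(\log n)^{14}$ and $x,y\in B_N$ satisfy $|x-y|\le vt$, then
\[
Z_{t,B_N}(x,y)\le2e^{-\ep_Nt/4}\sum_{0\le k\le t/2}Z_k(x,y).
\]
\end{lemma}

\begin{proof}
For large $n$ we have $C_1(|x-y|+(\log N)^{13})\le t/4$. Proposition \ref{beyond} gives
\[
\sum_{k>t/2}Z_{k,B_N}(x,y)\le e^{-\ep_Nt/2}G_{B_N}^{\ep_N}(x,y)\le e^{-\ep_Nt/4}G_{B_N}(x,y).
\]
This bounds $Z_{t,B_N}(x,y)$. Since $e^{-\ep_Nt/4}\le1/2$, it also shows that the terms with $k\le t/2$ make up at least half of $G_{B_N}(x,y)$.
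\end{proof}

\section{Critical forces: Upper and lower bounds}

\subsection{Upper bound on the Green function}

\begin{lemma}\label{upper}
For $r\ge2$ and $y\in B_r$, we have $\mu_r(y)\le-\alpha(y)+C\log r$. Consequently, on $\Omega_N$,
\begin{equation}\label{U}
G_{B_r(x)}(x,x+y)\le\exp\big(-\alpha(y)+Cr^{1/2}(\log N)^\chi\big)
\end{equation}
for all $x\in B_N$, $r\in[\log N,N]$ and $y\in B_r$.
\end{lemma}

\begin{proof}
For $y=0$, use \eqref{crude}. Fix $y\ne0$ and $\theta\in\K$. For $\eta\ge0$, let $F_\eta(x)$ be the sum of $e^{-\eta|\pi|}w(\pi)$ over the paths in $B_r(x)$ from $x$ to $x+y$ that visit $x+y$ only at their last step. Concatenate such paths from $iy$ to $(i+1)y$, for $0\le i<m$. The pieces can be recovered from the result by successive hitting times. Hence, for $\eta>0$,
\[
e^{m\theta\cdot y}\prod_{i=0}^{m-1}F_\eta(iy)\le\sum_{k\ge0}e^{-\eta k}Z_k^\theta.
\]
The right-hand side does not depend on $m$, and it is a.s.\ finite because $\Lambda(\theta)=0$. The variables $\log F_\eta(iy)$ are bounded, identically distributed and finitely dependent. By the law of large numbers, $\EE[\log F_\eta(0)]\le-\theta\cdot y$.

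Now let $\eta\downarrow0$ and optimize over $\theta\in\K$. Since $G_{B_r}(0,y)=F_0(0)G_{B_r}(y,y)\le Cr^2F_0(0)$, the first claim follows. The second follows from (G4).
\end{proof}

\subsection{Lower bound on the Green function}

\begin{lemma}\label{lower}
There are constants $C_2$ and $r_0$ such that, for all $\theta\in\partial\K$ and $r\ge r_0$,
\[
\psi(r):=\max_{|y|=r}\big(\mu_r(y)+\theta\cdot y\big)\ge-C_2\sigma_r.
\]
\end{lemma}

\begin{proof}
Consider a path in $B_{2r}$ from $0$ to a point $y$ with $|y|=2r$. Let $y_1$ be its first point with $|y_1|=r$. Let $y_2$ be its first subsequent point with $|y_2-y_1|=r$, which exists because $|y-y_1|\ge r$. Cutting at these points gives
\[
G_{B_{2r}}(0,y)\le\sum_{\substack{|y_1|=r\\|y_2-y_1|=r}}G_{B_r}(0,y_1)\,G_{B_r(y_1)}(y_1,y_2)\,G_{B_{4r}(y_2)}(y_2,y).
\]
Multiply by $e^{\theta\cdot y}$ and distribute this factor over the three pieces. If $r\ge r_0$, the event $\Omega_{4r}$ is nonempty, and we evaluate the inequality on it. Apply (G4) to the left-hand side and to the first two factors. Apply \eqref{U} and $\theta\cdot(y-y_2)\le\alpha(y-y_2)$ to the third. There are at most $Cr^{2d}$ terms, so we obtain the deterministic inequality
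\[
\psi(2r)\le2\psi(r)+C\sigma_r,\qquad r\ge r_0.
\]
Since $\sum_{i\ge0}2^{-i}\sigma_{2^ir}\le C\sigma_r$, iteration yields a constant $C_2$, independent of $\theta$, with
\[
2^{-j}\psi(2^jr)\le\psi(r)+C_2\sigma_r\qquad\text{for all }j\ge0.
\]

Suppose that $\psi(r)<-C_2\sigma_r$ for some $r\ge r_0$. Then there is an $\eta>0$ such that $\psi(R)\le-3\eta R$ for every $R$ of the form $2^jr$. Let $|\theta'-\theta|_1\le\eta$. We show that $\theta'\in\K$, which contradicts $\theta\in\partial\K$.

Take $n$ large and $y\in B_n$. If $|y|\le2\sqrt n$, then $Z_n(0,y)e^{\theta'\cdot y}\le e^{2|\theta'|_1\sqrt n}$. Otherwise choose $R=2^jr$ with $R\le|y|<2R$, so that $\sqrt n\le R\le n$. Cut the path at its first point $y_1$ with $|y_1|=R$. By (G4) and \eqref{U},
\[
Z_n(0,y)e^{\theta\cdot y}\le e^{\theta\cdot y}\sum_{|y_1|=R}G_{B_R}(0,y_1)\,G_{B_{2n}(y_1)}(y_1,y)\le e^{-3\eta R+C\sigma_n}.
\]
Replacing $\theta$ by $\theta'$ costs a factor at most $e^{2\eta R}$. Summing over $y$ gives $Z_n^{\theta'}\le e^{o(n)}$, so $\Lambda(\theta')=0$.
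\end{proof}

\subsection{Lower bound at fixed times}

\begin{proposition}\label{fixed}
For large $n$, all $z\in B_n$, all integers $u\in[(\log n)^2,n]$ and all $s\in[0,1]$,
\[
\log Z_u^\theta(z)\ge-Cu^{1/2}(\log n)^\chi-Csu\qquad\text{whenever }\rho(\theta)\ge1-s.
\]
\end{proposition}

\begin{proof}
Write $D=u^{1/2}(\log n)^\chi$. Suppose first that $\theta\in\partial\K$. By Lemma \ref{lower} and (G4), there is a $y$ with $|y|=u$ and
\[
G_{B_u(z)}(z,z+y)e^{\theta\cdot y}\ge e^{-CD}.
\]
Every path from $z$ to $z+y$ has at least $u$ steps. Cut it after exactly $u$ steps, at a point $x\in B_u(z)$, and note that $B_u(z)\subset B_{2u}(x)$. By \eqref{U},
\begin{align*}
G_{B_u(z)}(z,z+y)e^{\theta\cdot y}
&\le\sum_xZ_u(z,x)e^{\theta\cdot(x-z)}\,G_{B_{2u}(x)}(x,z+y)e^{\theta\cdot(z+y-x)}\\
&\le Z_u^\theta(z)e^{CD}.
\end{align*}
Hence $\log Z_u^\theta(z)\ge-CD$.

For a general force, write $\theta=a\theta_0$ with $a=\rho(\theta)$ and $\theta_0\in\partial\K$. Put $f(a')=\log Z_u^{a'\theta_0}(z)$. This function is convex and $|\theta_0|u$-Lipschitz, with $f(0)\le0$ and $f(1)\ge-CD$. There are three cases.
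\begin{itemize}
\item If $1-s\le a\le1$, the Lipschitz bound and \eqref{Kbounds} give $f(a)\ge-CD-Csu$.
\item If $a>1$ and $|\theta|\le b+\log2d$, then $a\le C$ by \eqref{Kbounds}. Convexity gives $f(a)\ge af(1)\ge-CD$.
\item If $|\theta|>b+\log2d$, then $f(a)\ge0$ by \eqref{straight}.\qedhere
\end{itemize}
\end{proof}

\section{Critical forces: Ballisticity and sharpness}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal E=\{|X_{j+t}-X_j|\le vt\}$. By the Markov property,
\[
Z_n^\theta Q_n^\theta(\mathcal E)=\sum_{|x-y|\le vt}Z_j(0,x)\,Z_t(x,y)\,e^{\theta\cdot y}Z^\theta_{n-j-t}(y).
\]
Only $x\in B_j$ contribute, and a path of $t$ steps from such a point stays in $B_n$. So Lemma \ref{slow} applies to $Z_t(x,y)$. After applying it, we drop the restriction on $x$ and $y$ and use the Markov property again. This gives
\begin{equation}\label{surgery}
Z_n^\theta Q_n^\theta(\mathcal E)\le2e^{-\ep_Nt/4}\sum_{0\le k\le t/2}Z^\theta_{n-t+k}.
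\end{equation}

Let $u=t-k\in[t/2,t]$ and $s=c_1(\log n)^{-2/d}$. By Proposition \ref{fixed},
\[
Z_n^\theta\ge Z^\theta_{n-u}\min_{z\in B_n}Z_u^\theta(z)\ge Z^\theta_{n-u}\exp\big(-Ct^{1/2}(\log n)^\chi-Cst\big),
\]
where $C$ does not depend on $c_1$. Substituting in \eqref{surgery}, we get
\[
Q_n^\theta(\mathcal E)\le2(t+1)\exp\big(-\ep_Nt/4+Ct^{1/2}(\log n)^\chi+Cst\big).
\]
Choose $c_1$ so small that $Cs\le\ep_N/16$ and $s\le\ep_N/8$. Since $t\ge(\log n)^{14}$,
\[
\frac{t^{1/2}(\log n)^\chi}{\ep_Nt}\le C(\log n)^{4/d+1/2-7}\to0,
\]
and likewise $\log(2t+2)=o(\ep_Nt)$, uniformly in $t$. Hence $Q_n^\theta(\mathcal E)\le e^{-\ep_Nt/8}\le e^{-st}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
The lower bound in \eqref{freebound} is Proposition \ref{fixed} with $u=n$ and $z=0$. For $y\in B_n$ and $0\le\lambda\le\ep_N$, Proposition \ref{beyond} and \eqref{U} give
\begin{equation}\label{point}
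Z_n(0,y)\le e^{-\lambda n}G^\lambda_{B_N}(0,y)\le\exp\big(-\lambda n+C_1\lambda|y|-\alpha(y)+C\sigma_n\big).
\end{equation}
We also have
\begin{equation}\label{gap}
\theta\cdot y-\alpha(y)\le-s\alpha(y)\le-s\kappa|y|.
\end{equation}
Take $\lambda=\min\{\ep_N,s\kappa/C_1\}$, multiply \eqref{point} by $e^{\theta\cdot y}$, and sum over $y\in B_n$. This proves the upper bound in \eqref{freebound}. For \eqref{cone}, take $\lambda=0$ in \eqref{point} and divide by $Z_n^\theta\ge e^{-C\sigma_n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corner}]
By \eqref{cone} and Theorem \ref{main}, with $Q_n^\theta$-probability at least $1/2$,
\[
\theta\cdot X_n\ge\alpha(X_n)-C\sigma_n\ge\kappa vn-C\sigma_n.
\]
Therefore $Z_n^{(1+s)\theta}\ge\frac12Z_n^\theta e^{s(\kappa vn-C\sigma_n)}$. Take logarithms, divide by $n$, and let $n\to\infty$. Since $\Lambda((1+s)\theta)=0$ for $-1\le s\le0$, the function $\Lambda$ has a corner at $\theta$.
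\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $r=\lfloor c(\log n)^{1/d}\rfloor$. If $c$ is small, a given cube of radius $r$ is a $0$-clearing with probability at least $n^{-1/4}$. The box $B_{\sqrt n}$ contains at least $c\sqrt n/\log n$ disjoint cubes of this radius. By independence and the Borel--Cantelli lemma, one of them is a $0$-clearing for large $n$.

Send the walk to the center of this clearing along a shortest path, and keep it in the clearing afterwards. By \eqref{stay} and \eqref{Kbounds},
\begin{equation}\label{park}
Z_n^\theta Q_n^\theta(|X_n|\le\sqrt n)\ge e^{-C\sqrt n-Cn/r^2}\ge\exp\big(-Cn(\log n)^{-2/d}\big)
\end{equation}
for every $\theta\in\K$. Since $Z_n^\theta\le e^{C\sigma_n}$ by \eqref{freebound}, this proves (a).

The bound \eqref{park} is also a lower bound on $Z_n^\theta$. Combining it with \eqref{gap} and with \eqref{point} for $\lambda=0$ gives
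\[
Q_n^\theta(X_n=y)\le\exp\big(-s\kappa|y|+Cn(\log n)^{-2/d}\big).
\]
Summing over $y\in B_n$ in the stated range proves (b).
\end{proof}

\section{One dimension: The critical velocity}

\begin{proof}[Proof of Theorem \ref{lln}]
By reflection, it suffices to take $\theta=\theta_c$. Here $\alpha(y)=\theta_c|y|$, so \eqref{cone} and Theorem \ref{main} give $Q_n^\theta(X_n<0)\to0$.

Let $0\le y\le n$. There is only one self-avoiding path from $0$ to $y$. The identity \eqref{loops}, which also holds for negative $\lambda$, becomes
\begin{equation}\label{line}
\log\frac{G^\lambda_{B_N}(0,y)}{G_{B_N}(0,y)}=\lambda y+\sum_{i=0}^y\big(h_i(\lambda)-h_i(0)\big),
\end{equation}
where $h_i(\lambda)=\log G^\lambda_{A_i}(i,i)$. By (G1), for $|\lambda|\le\ep_N$,
\[
0\le h_i'(\lambda)\le C\ep_N^{-2},\qquad 0\le h_i''(\lambda)\le C\ep_N^{-3}.
\]

For $1\le i\le n$, the loops counted by $h_i$ are those that stay in $[i,N]$. They include all loops of length at most $n$ counted in the definition of $T(i)$. Both $h_i'(0)$ and $T(i)-1$ are ratios whose denominators are at least one, and the numerator of $h_i'(0)$ is at most $C\ep_N^{-2}$. Hence
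\[
|1+h_i'(0)-T(i)|\le C\ep_N^{-2}\sum_{k>n}kZ_k^0(i).
\]
Sum the right-hand side over $1\le i\le n$. By \eqref{annealed} and \eqref{range}, the result has an expectation that is summable in $n$, so it tends to zero a.s. Moreover, by the ergodic theorem,
\[
\max_{0\le y\le n}\Big|\sum_{i=1}^yT(i)-\frac y{v_c}\Big|=o(n)\qquad\text{a.s.}
\]

Take $\lambda=\pm n^{-1/4}$. Then $n\lambda^2\ep_N^{-3}=o(n^{3/4})$, and Taylor's formula shows that \eqref{line} equals $\lambda y/v_c+o(n^{3/4})$, uniformly in $y$. For either sign of $\lambda$ we have $Z_n(0,y)\le e^{-\lambda n}G^\lambda_{B_N}(0,y)$. Choose the better sign, and use \eqref{U} together with $Z_n^\theta\ge e^{-C\sigma_n}$. This gives
\[
Q_n^\theta(X_n=y)\le\exp\big(-n^{-1/4}|n-y/v_c|+o(n^{3/4})\big).
\]
Summing over $y\in[0,n]$ with $|y-v_cn|\ge\delta n$ finishes the proof.
\end{proof}

\appendix

\section{The spectral gap in a box}\label{appgap}

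Let $P$ be the transition operator of the free walk. For a finite set $A$, let $M_A$ be the restriction of $e^{-V/2}Pe^{-V/2}$ to $A$. This matrix is symmetric and has nonnegative entries. Its norm is therefore its largest eigenvalue, and it increases with $A$. Since
\[
Z_{k,A}(x,y)=e^{(V(y)-V(x))/2}M_A^k(x,y),
\]
(G1) is a consequence of the following standard estimate.

\begin{lemma}\label{gaplemma}
If $c_0$ is small and $N$ is sufficiently large, then $\|M_{B_N}\|\le e^{-2\ep_N}$ with probability at least $1-N^{-2d-4}$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $p=\PP(V(0)\ge\delta)>0$, and let $O=\{x:V(x)\ge\delta\}$. Partition $\Z^d$ into cubes of side $\ell=\lceil C(\log N)^{1/d}\rceil$. If $C$ is large, Hoeffding's inequality shows that, with the stated probability, every cube $D$ of the partition that meets $B_N$ satisfies $|D\cap O|\ge p|D|/2$.

Let $g$ be a function with mean $\bar g$ on such a cube. Then
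\[
|D|\bar g^2\le\frac4p\Big(\sum_{D\cap O}g^2+\sum_D(g-\bar g)^2\Big).
\]
Together with the Poincar\'e inequality on $D$, this gives
\[
\sum_Dg^2\le C\sum_{D\cap O}g^2+C\ell^2\sum_{x\sim y\in D}(g(x)-g(y))^2.
\]
Now let $f$ be supported in $B_N$, take $g=e^{-V/2}f$, and sum over the cubes. We obtain
\[
\|f\|_2^2-\langle f,M_{B_N}f\rangle=\sum_x(e^{V(x)}-1)g(x)^2+\langle g,(I-P)g\rangle
\ge c\ell^{-2}\|g\|_2^2.
\]
Since $\|g\|_2^2\ge e^{-b}\|f\|_2^2$, the claim follows.
\end{proof}

\section{Sums along self-avoiding paths}\label{appgreedy}

\begin{proof}[Proof of (G2)]
Write $\ep=\ep_N$ and $\xi_h(x)=Z_h^0(x)^{1/2}\in[0,1]$. Under (G1),
\[
e^{\ep k}Z_{k,B_N}(x,x)\le Z_{k,B_N}(x,x)^{1/2}\le\min\{e^{-\ep k},\xi_k(x)\}.
\]
The function $\xi_k(x)$ decreases in $k$, and $\sum_{k>\ep^{-2}}ke^{-\ep k}\le C$. Therefore
\begin{equation}\label{dyadic}
Y(x)\le C+2\sum_hh^2\xi_h(x),
\end{equation}
where $h$ runs over the powers of two in $[1,\ep^{-2}]$.

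Fix such an $h$. By \eqref{annealed} and \eqref{range}, $p_h:=\EE[\xi_h(0)]\le Ce^{-ch^{1/3}}$. The variable $\xi_h(x)$ depends only on the potential in $B_{h-1}(x)$. So these variables are independent within each of the $q=(2h)^d$ cosets of $2h\Z^d$. Apply H\"older's inequality over the cosets, and use $e^a\le1+2a$ on $[0,1]$. For every finite set $D$, this gives
\begin{equation}\label{mgf}
\EE\Big[\exp\Big(q^{-1}\sum_{x\in D}\xi_h(x)\Big)\Big]\le e^{2p_h|D|}.
\end{equation}

Let $L=h^{d+3}$. Given a path $\gamma$ in $B_N$, put $m=\lfloor|\gamma|/L\rfloor$ and $z_i=\lfloor\gamma_{iL}/L\rfloor$ for $0\le i\le m$, with integer parts taken in each coordinate. Then $z_0\in B_N$, $|z_{i+1}-z_i|\le1$, and
\[
\gamma\subset D(z):=\bigcup_{i=0}^mB_{2L}(Lz_i).
\]
For each $m$ there are at most $(2N+1)^d3^{dm}$ such sequences $z$. Also $p_h|D(z)|\le p_h(5L)^d(m+1)\le C(m+1)$, uniformly in $h$. Apply \eqref{mgf}, Markov's inequality and a union bound over $z$, $m$ and $h$. If $C'$ is large, then with probability at least $1-N^{-3}$,
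\[
\sum_{x\in D(z)}\xi_h(x)\le C'q(m+\log N)\qquad\text{for all }z,\ m\text{ and }h.
\]
On this event, if (G1) holds and $\gamma$ is self-avoiding, \eqref{dyadic} gives
\begin{align*}
\sum_{x\in\gamma}Y(x)&\le C(|\gamma|+1)+C\sum_hh^{d+2}\big(|\gamma|h^{-d-3}+\log N\big)\\
&\le C|\gamma|+C\ep^{-2(d+2)}\log N.
\end{align*}
Finally, $\ep^{-2(d+2)}=C(\log N)^{4+8/d}\le C(\log N)^{12}$.
\end{proof}

\section{Concentration of the Green function}\label{appconc}

We use the following form of Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Tal}. If $\PP$ is a product measure on $[0,b]^I$ with $I$ finite, and $S$ is a closed convex subset of positive measure, then
\begin{equation}\label{tal}
\PP(S)\,\PP\big(\operatorname{dist}_2(V,S)\ge a\big)\le e^{-a^2/(4b^2)},\qquad a\ge0,
\end{equation}
where $\operatorname{dist}_2$ is the Euclidean distance.

\begin{proof}[Proof of (G4)]
Fix $r\in[\log N,N]$ and $y\in B_r$, and write $G=G_{B_r}$ and $\ep=\ep_N$. The function $F=\log G(0,y)$ is a smooth convex function of $V\in[0,b]^{B_r}$. Let $\tilde E$ denote expectation under the measure $w(\pi)/G(0,y)$ on paths from $0$ to $y$ in $B_r$. Then $-\partial F/\partial V(z)=\tilde E[L_z]$, where $L_z$ counts the visits to $z$ before time $|\pi|$.

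Let $\mathcal G=\{\|M_{B_r}\|\le e^{-2\ep}\}$. By Lemma \ref{gaplemma}, $\PP(\mathcal G^c)\le N^{-2d-4}$. The ratio $G(0,z)/G(z,z)$ is the weight of the paths from $0$ stopped on first reaching $z$. Its product with $G(z,y)$ is thus at most $G(0,y)$. Hence, on $\mathcal G$,
\[
\tilde E[L_z]\le\frac{G(0,z)G(z,y)}{G(0,y)}\le G(z,z)\le\frac C\ep.
\]
By Jensen's inequality and \eqref{crude}, also on $\mathcal G$,
\[
\sum_z\tilde E[L_z]=\tilde E[|\pi|]\le\frac1\ep\log\frac{G^\ep_{B_r}(0,y)}{G(0,y)}\le\frac1\ep\Big(\log\frac C\ep+Cr\Big)\le\frac{Cr}\ep.
\]
Thus $|\nabla F|_2\le\Gamma:=Cr^{1/2}/\ep$ on $\mathcal G$.

Let $a<a'$. By convexity, a point of $\mathcal G$ with $F\ge a'$ lies at distance at least $(a'-a)/\Gamma$ from the convex set $\{F\le a\}$. So \eqref{tal} gives
\[
\PP(F\le a)\,\PP(F\ge a',\ \mathcal G)\le\exp\Big(-\frac{(a'-a)^2}{4b^2\Gamma^2}\Big).
\]
Take first $a$, and then $a'$, to be a median $\bar F$ of $F$, with $a'-a=C\Gamma(\log N)^{1/2}$. For large enough $C$ we obtain
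\begin{equation}\label{median}
\PP\big(|F-\bar F|>Cr^{1/2}(\log N)^\chi\big)\le CN^{-2d-4}.
\end{equation}

When $N$ is large, so is $r$, and \eqref{median} also applies with $N$ replaced by $r$. Since $|F|\le Cr$ by \eqref{crude}, it follows that $|\mu_r(y)-\bar F|\le C\sigma_r$. We may therefore replace $\bar F$ by $\mu_r(y)$ in \eqref{median}. Translation invariance and a union bound over at most $N(2N+1)^{2d}$ triples $(x,r,y)$ complete the proof.
\end{proof}

\end{document}
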